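\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\spread}{sp}
\DeclareMathOperator{\strength}{str}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[An Exponential Bound for Singular Points of ISGNs]{An Exponential Bound for the Number of Singular Points of Integral Stationary Geodesic Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integral stationary geodesic network of length $L$ in a Riemannian manifold of any dimension has locally at most $Ce^{CL}$ singular points, which settles Spencer's Bus Stop Problem. We also show that exponential growth occurs, already in the plane.
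\end{abstract}

\maketitle

\section{Introduction}

An \emph{integral stationary geodesic network}, or ISGN, in a Riemannian $n$-manifold is a locally finite graph, embedded with geodesic edges and weighted by positive integers, such that the weighted unit tangents at each vertex cancel. Its \emph{singular points} are the points where three or more edges meet. Allard and Almgren \cite{AA} showed that every stationary integral $1$-varifold is of this form. It is natural to ask whether the length of such a network controls the number of its singular points. Becker-Kahn asked this for closed manifolds (see \cite[Section 2]{NP}), and Bosch \cite{Bosch} states the following local version.

\begin{conjecture}[Spencer's Bus Stop Problem]\label{conj}
Let $U\subset\subset V\subset\subset M$ be open subsets of a Riemannian manifold $M$. The number of singular points in $U$ of an ISGN with length at most $L$ in $V$, counted with multiplicity, is bounded in terms of $M,U,V$ and $L$.
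\end{conjecture}

For surfaces this follows from work of Frolov \cite{Frolov}, whose results we quote from \cite{Bosch}. In higher dimensions, Bosch proved a limiting case in $\R^n$: if a sequence of ISGNs converges weakly to a line of multiplicity $k$, then in each compact set its members eventually have at most $C(n,k)$ singular points. He indicates the value $C(n,k)\le n^{\frac32(k-1)}(5k)^{k^2}$. In the same situation with $n=2$, Frolov's bound is $(50k)^{8k^2}$.

In this paper we prove the conjecture in every dimension, and show that the true order of growth is exponential.

\subsection{Main Theorems}
Throughout, $n\geq 2$. The letters $C,c$ and the constants implicit in $O(\cdot)$ are absolute. In particular, they do not depend on $n$.

\begin{theorem}\label{thm:main}
Let $p$ be a point of a Riemannian $n$-manifold. Suppose that $|\sec|\le1$ on $B_2(p)$ and that the injectivity radius is at least $1$ at each point of $B_1(p)$. Then an ISGN in $B_1(p)$ of length at most $L$ has at most $Cn^{12}e^{14L}$ singular points in $B_{1/2}(p)$.
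\end{theorem}

\begin{corollary}\label{cor:conj}
Conjecture \ref{conj} holds, with a bound $ae^{bL}$ where $a$ and $b$ depend only on $M,U,V$.
\end{corollary}

Taking $U=V=M$ answers Becker-Kahn's question on every closed manifold. In Euclidean space the bound does not depend on the dimension. Finite networks and their ends are defined in Section \ref{sec:networks}.

\begin{theorem}\label{thm:euclid}
Let $k\ge1$.
\begin{enumerate}
\item A finite network in $\R^n$ with at most $k$ ends has at most $C\,15^k$ singular points.
\item If ISGNs $X_i$ in $\R^n$ converge weakly, as Radon measures, to a line of multiplicity $k$, and $K$ is compact, then for large $i$ there are at most $C\,225^k$ singular points of $X_i$ in $K$.
\item A finite graph in $\R^n$ with straight edges and positive integer multiplicities, with $b$ unbalanced vertices and total imbalance $I$, has at most $C\,15^{I+2b}$ balanced vertices of degree at least three.
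\end{enumerate}
\end{theorem}

The imbalance of a vertex is the norm of the weighted sum of its unit tangents. Part (3) extends Gromov's conjecture \cite[Conjecture 3.4.1]{NP} from the plane, where a bound follows from \cite{Frolov}, to all dimensions. These bounds are optimal up to the base of the exponential.

\begin{theorem}\label{thm:lower}
\leavevmode
\begin{enumerate}
\item For each $k\geq1$ there is a sequence of ISGNs in $\R^2$ converging weakly to a line of multiplicity $k$, each with at least $2^{\lfloor k/10\rfloor}-1$ singular points in a fixed compact set. With $38$ in place of $10$, all edges can be taken to have multiplicity one.
\item For a residual set of $H>0$, the flat torus $\R^2/(\Z\times H\Z)$ contains ISGNs of arbitrarily large length $L$ with at least $2^{L/11}$ singular points.
\end{enumerate}
\end{theorem}

Thus the best constant in Bosch's theorem satisfies
\[2^{\lfloor k/10\rfloor}-1\le C(n,k)\le C\,225^k\qquad\text{for all }n\ge2.\]
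We do not determine the best base.

\subsection{Relation to Earlier Arguments}
From \cite{Bosch} we take the description of a nearly straight network as a system of colliding strands, the use of spreads and strengths, and the induction over time intervals on which the system is disconnected. Splitting a particle system into non-interacting subfamilies goes back to work on hard balls by Vaserstein \cite{Vas} and Illner \cite{Ill}; see \cite{BFK,Burdzy} for uniform bounds. Our estimate of the total strength adapts Serre's use of his determinant inequality to count strong collisions \cite{Serre1,Serre2}. The linearized problem in Section \ref{sec:examples} is a linear point billiard as in \cite{FKM}. The search for our examples was prompted by the hard ball systems with exponentially many collisions of Burago and Ivanov \cite{BI}, though the construction is different. Apart from standard comparison geometry, the proofs are self-contained.

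\subsection{Paper Organization}
Section \ref{sec:networks} fixes definitions and coordinates. Section \ref{sec:technical} states the main technical theorem, which concerns networks in a very small ball, together with a theorem on clusters of nearly parallel strands. The cluster theorem is proved in Sections \ref{sec:excess} and \ref{sec:gaps}. Section \ref{sec:strength} bounds the total strength of the singular points, and Section \ref{sec:global} uses this to cut an arbitrary network into polynomially many clusters. The examples are built in Section \ref{sec:examples}, and the upper bounds stated above are deduced in Section \ref{sec:proofs}.

\subsection{On the use of AI}
This paper was researched and written by an AI model.

\section{Geodesic Networks}\label{sec:networks}

We write $\Theta$ for the multiplicity of a network, $\mu=\Theta\,\mathcal H^1$ for its length measure, and $s$ for a unit tangent. A vertex is \emph{balanced} if the outgoing unit tangents satisfy $\sum\Theta_is_i=0$. Balanced vertices of degree two are erased. When we take a union of segments, multiplicities add on overlaps and crossings become vertices.

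\begin{definition}
A \emph{finite network} is a finite embedded graph $G$ whose edges are geodesic segments with positive integer multiplicities, and in which each vertex either has degree one (an \emph{end}) or is balanced of degree at least three (a \emph{singular point}). Each end is counted with the multiplicity of its edge.
\end{definition}

Let $f$ be a smooth function, and integrate its second derivative along each edge. The boundary terms cancel at balanced vertices, which gives the first variation formula
\begin{equation}\label{eq:fv}
\int_G\nabla^2f(s,s)\,d\mu=\sum_{\text{ends}}\Theta\,df(s_{\rm out}).
\end{equation}

We use the Hessian and Rauch comparison theorems in the following form. Suppose $|\sec|\le\rho^2$, let $r=d(a,\cdot)$, and let $v^\perp$ be the part of $v$ orthogonal to $\nabla r$. Within the injectivity radius of $a$, and for $\rho r\le1$,
\[\rho\cot(\rho r)\,|v^\perp|_g^2\le\nabla^2r(v,v)\le\rho\coth(\rho r)\,|v^\perp|_g^2,\]
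and $d\exp_a$ multiplies lengths by a factor between $\sin(\rho r)/(\rho r)$ and $\sinh(\rho r)/(\rho r)$.

\begin{lemma}[Monotonicity]\label{lem:mono}
In the setting of Theorem \ref{thm:main}, let $X$ be the ISGN and let $q\in X\cap B_{1/2}(p)$. For almost every $r<\frac12$, the set $X\cap\overline{B_r(q)}$ is a finite network whose number of ends satisfies $k(r)\le\frac{d}{dr}\mu(B_r(q))$. Moreover
\[2\sin r\le\mu(B_r(q))\le\frac{L\sin r}{\sin(1/2)}\qquad(0<r\le\tfrac12).\]
\end{lemma}

\begin{proof}
The first statement follows from Sard's theorem and the coarea inequality. On $B_r(q)$ the function $f=\frac12d(q,\cdot)^2$ satisfies $\nabla^2f\ge(r\cot r)g$, so \eqref{eq:fv} gives $\cot r\,\mu(B_r(q))\le k(r)$. Hence $\mu(B_r(q))/\sin r$ is nondecreasing. Its limit at $r=0$ is at least $2$.
\end{proof}

In coordinates, $|\cdot|$ is the Euclidean norm, $E_1$ is the first basis vector, superscripts denote components, and $\Gamma$ is the Christoffel form. We write $1\pm\eta$ for a factor in $[1-\eta,1+\eta]$.

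\begin{definition}
An \emph{$\eta$-chart} is a coordinate system centered at $q$ on a convex ball $B_{10}(q)$, on which the injectivity radius is at least $20$, whose image contains $\{|x|\le3\}$, and which has the following properties.
\begin{itemize}
\item[(C1)] $|v|_g=(1\pm\eta)|v|$, $\ |\Gamma(v,v')|\le\eta|v||v'|$, and $d(x,x')=(1\pm\eta)|x-x'|$.
\item[(C2)] For $|a|\le2$, put $r=d(a,\cdot)$ and $\omega=r^{-1}\exp_a^{-1}$. On $\{|x|\le2\}\setminus\{a\}$,
\begin{gather*}
\nabla^2r(v,v)=(1\pm\eta)\frac{|v^\perp|_g^2}{r},\qquad |d\omega(v)|_g\le(1+\eta)\frac{|v^\perp|_g}{r},\\
d(x,x')\le(1+\eta)|\exp_a^{-1}x-\exp_a^{-1}x'|_g.
\end{gather*}
\end{itemize}
\end{definition}

These properties survive an orthogonal change of coordinates, and the standard coordinates on $\R^n$ have them for every $\eta$. By (C1), the first derivatives of $g$ are $O(\eta)$, and the unit tangent of a geodesic changes at rate $O(\eta)$.

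\begin{lemma}\label{lem:chart}
There is an absolute $c_0>0$ with the following property. In the setting of Theorem \ref{thm:main}, let $q\in B_{1/2}(p)$, $0<\eta\le\frac1{10}$ and $\rho=c_0\eta/\sqrt n$. Then the metric $\rho^{-2}g$ has an $\eta$-chart centered at $q$.
\end{lemma}

\begin{proof}
We work in the rescaled metric, where $|\sec|\le\rho^2$ and the injectivity radius is at least $1/\rho$. In particular $B_{10}(q)$ is convex. Let $e_1,\dots,e_n$ be an orthonormal basis at $q$, let $R=1/(4\rho)$, and put $F^\alpha=R-d(\exp_q(Re_\alpha),\cdot)$. Then $dF_q$ is an isometry. On $B_{10}(q)$, Hessian comparison gives $|\nabla^2F(v,v')|=O(\sqrt n\rho)|v|_g|v'|_g$. Integrating along geodesics,
\[|dF(v)|=(1+O(\sqrt n\rho))|v|_g,\qquad|F(x)-F(x')|=(1+O(\sqrt n\rho))\,d(x,x').\]
So $F$ is a chart whose image contains $\{|x|\le3\}$. In this chart $\Gamma=-\nabla^2F$, which proves (C1). Property (C2) follows from the comparison theorems and the Gauss lemma, with errors $O(\rho^2)$.
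\end{proof}

\section{Main Technical Theorem}\label{sec:technical}

All of our upper bounds follow from a statement about very small networks.

\begin{theorem}\label{thm:technical}
There is an absolute $c>0$ with the following property. Let $k\ge2$ and $\eta=cn^{-3}k^{-2}$. A finite network with at most $k$ ends, lying in the region $\{|x|\le\eta\}$ of an $\eta$-chart, has at most $Cn^5k^5\,220^{k/2}$ singular points.
\end{theorem}

The exponential factor comes from families of nearly parallel strands. For these we regard $x^1$ as time.

\begin{definition}
An \emph{$\epsilon$-cluster of size $m$} over a compact interval $I$ is a family of curves $\gamma_1,\dots,\gamma_m$ in an $\epsilon$-chart, each made of finitely many geodesic segments and parametrized by $\gamma_i^1(t)=t\in I$, whose forward one-sided $g$-unit tangents $s_i(t\pm)$ satisfy the following.
\begin{itemize}
\item[(a)] $\sum_i|\gamma_i(t)|^2\le\epsilon^2$ and $\sum_i|s_i(t\pm)-E_1|^2\le\epsilon^2$.
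\item[(b)] For each $t$ interior to $I$ and each point $x$,
\[\sum_{i:\,\gamma_i(t)=x}s_i(t-)=\sum_{i:\,\gamma_i(t)=x}s_i(t+).\]
\end{itemize}
A \emph{collision} is a point $x$ for which the vectors occurring in (b) are not all equal.
\end{definition}

A subfamily which does not meet the other curves over some subinterval is an $\epsilon$-cluster over that subinterval. Reversing time and reflecting $x^1$ also takes clusters to clusters.

\begin{theorem}\label{thm:cluster}
There is an absolute $\epsilon_0>0$ such that an $\epsilon_0$-cluster of size $m$ has at most $m\,220^{m-1}$ collisions.
\end{theorem}

\section{Radial Excess}\label{sec:excess}

In this section we fix an $\epsilon$-cluster of size $m\ge2$ over $I$, where $\epsilon$ is below a small absolute constant, and we put $\kappa=\sqrt\epsilon$. Our aim is to show that, seen from a suitable point, the shape of the cluster changes by only a bounded amount.

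\begin{definition}
For an $m$-tuple $u=(u_i)$ in a Euclidean space, let $\|u\|^2=\sum|u_i|^2$. The \emph{spread} of $u$ is the seminorm given by
\[\spread(u)^2=\min_y\sum_i|u_i-y|^2=\frac1m\sum_{i<j}|u_i-u_j|^2.\]
The minimum is attained at the mean. We put $D(t)=\spread(\gamma(t))$ and, for $t<\max I$, $w(t)=\spread(s(t+))$.
\end{definition}

By (a), we have $D,w\le\epsilon$ and $|I|\le2\epsilon$. Given an \emph{apex} $a$ with $|a|\le2$, let $r$ and $\omega$ be as in (C2), put $Z=\nabla r$ and $\ell=x^1-a^1$, and consider the cone
\[K_a=\{x:\ |x|\le1,\ \ell>0,\ |x-a-\ell E_1|\le\kappa\ell\}.\]
We regard $\omega$ as taking values in the Euclidean space $(T_aM,g)$.

\begin{lemma}\label{lem:cone}
On $K_a$ we have $r=(1+O(\kappa))\ell$ and $Z=E_1+O(\kappa)$. If $x,x'\in K_a$ have the same first coordinate, then
\[|Z(x)-Z(x')|\le(1+O(\kappa))\frac{|x-x'|}{\ell},\qquad|\omega(x)-\omega(x')|\ge(1-O(\kappa))\frac{|x-x'|}{\ell}.\]
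\end{lemma}

\begin{proof}
The tangent of the geodesic from $a$ to $x$ changes by $O(\epsilon)$, so $x-a=r(Z(x)+O(\epsilon))$. With (C1), this gives the first statement. The coordinate derivative of $Z$ in the direction $v$ is $\nabla_vZ-\Gamma(v,Z)$. Since $\ell\le3$, its norm is at most $(1+O(\kappa))|v|/\ell$ by (C2). The segment $[x,x']$ lies in $K_a$, and integrating along it gives the bound for $Z$.

This segment is orthogonal to $E_1$, so also $|r(x)-r(x')|=O(\kappa)|x-x'|$. The bound for $\omega$ now follows from
\[(1-O(\epsilon))|x-x'|^2\le|\exp_a^{-1}x-\exp_a^{-1}x'|^2=(r(x)-r(x'))^2+r(x)r(x')|\omega(x)-\omega(x')|^2.\qedhere\]
\end{proof}

\begin{definition}
Suppose all the curves lie in $K_a$ over an interval $I'\subset I$. For $t\in I'$, put $\ell(t)=t-a^1$ and $\omega(t)=(\omega(\gamma_i(t)))_{i}$. The \emph{radial excess} $\cE_a(t)\geq 0$ is defined by
\[\cE_a(t)^2=\sum_i|s_i(t\pm)-Z(\gamma_i(t))|_g^2=\sum_i\big(2-2g(s_i(t\pm),Z(\gamma_i(t)))\big).\]
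\end{definition}

By (b), the last sum does not depend on the sign. Hence $\cE_a$ is continuous across collisions.

\begin{lemma}[Decay of Excess]\label{lem:decay}
For $t,t'\in I'$,
\begin{equation}\label{eq:decay}
\cE_a(t)=\cE_a(t')\left(\frac{\ell(t')}{\ell(t)}\right)^{1+O(\kappa)}.
\end{equation}
Wherever they are defined on $I'$, the following quantities satisfy
\begin{equation}\label{eq:three}
\|\omega'\|\le(1+O(\kappa))\frac{\cE_a}{\ell},\quad\ \spread(\omega)\ge(1-O(\kappa))\frac D\ell,\quad\ w\le(1+O(\kappa))\Big(\frac D\ell+\cE_a\Big).
\end{equation}
\end{lemma}

\begin{proof}
Along a geodesic piece, the angle between $s$ and $Z$ is $O(\kappa)$, so $|s^\perp|_g^2=(1+O(\kappa))|s-Z|_g^2$. The arclength derivative of $|s-Z|_g^2=2-2\,dr(s)$ is therefore
\[-2\nabla^2r(s,s)=-(2+O(\kappa))\,|s-Z|_g^2/\ell.\]
Arclength and time agree up to a factor $1+O(\epsilon)$. Thus $(\cE_a^2)'=-(2+O(\kappa))\cE_a^2/\ell$ at all but finitely many times, and \eqref{eq:decay} follows by continuity.

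The first bound in \eqref{eq:three} is (C2). The second follows by summing Lemma \ref{lem:cone} over pairs. So does the third, since $\spread(s)\le\spread(Z(\gamma))+\|s-Z(\gamma)\|$.
\end{proof}

Next we choose the apex, by following the mean direction of the cluster backward.

\begin{lemma}\label{lem:apex}
Let $t_*\in I$ with $t_*<\max I$, and let $0<\tau\le1$ satisfy $D(t_*)\le\epsilon\tau$. There is an apex $a$ with $\ell(t_*)=\tau$ such that the curves lie in $K_a$ for $t\ge t_*$, and
\[\cE_a(t_*)\le(1+O(\kappa))\big(w(t_*)+D(t_*)/\tau\big).\]
If $\tau=1$, the curves lie in $K_a$ over all of $I$.
\end{lemma}

\begin{proof}
All quantities are evaluated at $t_*$. Let $\bar x$ and $\bar s$ be the means of the $\gamma_i$ and of the $s_i=s_i(t_*+)$. Let $\bar g$ be the metric at $\bar x$, and put $\hat s=\bar s/|\bar s|_{\bar g}$. Since $|s_i|_{\bar g}^2=1+O(\epsilon|\gamma_i-\bar x|)$,
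\[|\bar s|_{\bar g}^2=\frac1m\sum|s_i|_{\bar g}^2-\frac1m\sum|s_i-\bar s|_{\bar g}^2=1+O\Big(\frac{\epsilon D}{\sqrt m}+\frac{w^2}{m}\Big).\]
Hence $\sqrt m\,|\bar s-\hat s|=O(\epsilon)(D+w)$, and $\hat s=E_1+O(\epsilon)$.

Follow the geodesic through $\bar x$ with velocity $\hat s$ backward to the point $a$ with $a^1=t_*-\tau$. Its velocity remains $E_1+O(\epsilon)$. So $|a|\le2$, $\bar x-a=\tau(E_1+O(\epsilon))$, and $Z(\bar x)=\hat s$. As $|\gamma_i(t_*)-\bar x|\le\epsilon\tau$ and $\gamma_i'=E_1+O(\epsilon)$, we get
\[\gamma_i(t)-a=\ell(t)E_1+O(\epsilon)(\tau+|t-t_*|).\]
This proves both containments. Finally, by Lemma \ref{lem:cone},
\begin{align*}
\|s-Z(\gamma)\|&\le\|s-\bar s\|+\sqrt m\,|\bar s-\hat s|+\|Z(\bar x)-Z(\gamma)\|\\
&\le w+O(\epsilon)(D+w)+(1+O(\kappa))D/\tau.\qedhere
\end{align*}
\end{proof}

A distant apex gives a substitute for conservation of energy. Apply Lemma \ref{lem:apex} with $t_*=t$ and $\tau=1$. Then $\ell=1+O(\epsilon)$ on $I$, so $\cE_a$ is constant up to a factor $1+O(\kappa)$ by \eqref{eq:decay}. By \eqref{eq:three}, for all $t,t'<\max I$ in $I$,
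\begin{equation}\label{eq:energy}
w(t')\le(1+O(\kappa))\big(w(t)+D(t)+D(t')\big).
\end{equation}

\begin{proposition}\label{prop:shape}
Suppose that $D$ attains its minimum over $I$ at $t_0<\max I$. If $D(t_0)=0$, there are no collisions after time $t_0$. If $D(t_0)>0$, there are an apex $a$ and a number $h>0$ such that the curve $\omega(t)$, $t_0\le t\le\max I$, is defined, has length at most $7h$ in the norm $\|\cdot\|$, and satisfies $\spread(\omega(t))\ge h$ throughout.
\end{proposition}

\begin{proof}
If $D(t_0)=0$, take the common point $\gamma_i(t_0)$ as the apex. The curves lie in $K_a$ for $t>t_0$, and just after $t_0$ they are radial geodesics. So $\cE_a=0$ there, and hence for all $t>t_0$ by \eqref{eq:decay}. Every tangent then equals $Z$, so there is no further collision.

Otherwise put $\lambda=\max(w(t_0),D(t_0))\le\epsilon$ and $\tau=D(t_0)/\lambda$. Take the apex from Lemma \ref{lem:apex} with $t_*=t_0$. Then
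\[\cE_a(t)\le(2+O(\kappa))\,\lambda\,(\tau/\ell)^{1-O(\kappa)},\qquad\ell=\tau+t-t_0.\]
Integrating the first bound in \eqref{eq:three}, we see that the length of $\omega$ is at most $(2+O(\kappa))\lambda$.

We claim that $D(t)/\ell\ge(\frac13-O(\kappa))\lambda$ for $t_0\le t<\max I$. If $\ell\le3\tau$, this follows from $D(t)\ge D(t_0)=\lambda\tau$. Suppose $\ell>3\tau$. Then $\frac23\ell<t-t_0\le2\epsilon$, so $\ell\le3\epsilon$ and $\tau<1$. In particular $\lambda=w(t_0)$ and $D(t_0)\le D(t)\le3\epsilon D(t)/\ell$. By \eqref{eq:energy} and \eqref{eq:three},
\[\lambda\le(1+O(\kappa))\Big(\frac{D(t)}\ell+\cE_a(t)\Big)\le(1+O(\kappa))\frac{D(t)}{\ell}+\Big(\frac23+O(\kappa)\Big)\lambda,\]
which proves the claim. By \eqref{eq:three} and continuity, $h=\frac3{10}\lambda$ works when $\epsilon$ is small.
\end{proof}

\section{Gaps and Collisions}\label{sec:gaps}

We now look for gaps in the configuration $\omega(t)$. The following lemma says that a narrow gap is needed only when it reduces the size of every class by a large amount. This trade-off is what makes the final bound exponential in $m$.

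\begin{lemma}\label{lem:gap}
Let $m\ge2$ and $\spread(u_1,\dots,u_m)\ge h>0$. There are an integer $1\le j<m$ and a partition of $\{1,\dots,m\}$ into classes of size at most $m-j$, such that $|u_i-u_{i'}|>h/(11j^2)$ whenever $i$ and $i'$ lie in different classes.
\end{lemma}

\begin{proof}
Scale so that $h=1$. Let $\mathcal G_j$ be the graph joining $i$ to $i'$ when $|u_i-u_{i'}|\le1/(11j^2)$, and let $J=\lceil m/2\rceil$. If the lemma fails, then for each $j\le J$ the graph $\mathcal G_j$ has a component $S_j$ with $|S_j|>m-j$. Each $S_j$ has more than $m/2$ elements, so it meets $S_J$, and hence contains it.

Relabel the points so that $m\in S_J$ and so that, for $i=m-1,\dots,1$ in turn, $u_i$ is a remaining point closest to $\{u_{i+1},\dots,u_m\}$. Put $j=\min(i,J)\ge i/2$. The set $\{i+1,\dots,m\}$ meets $S_j$ and has fewer elements, so some edge of $\mathcal G_j$ leaves it. Hence $u_i$ is within $4/(11i^2)$ of a point of larger index. Following these steps up to $u_m$ gives
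\[|u_i-u_m|\le\sum_{l\ge i}\frac4{11l^2}\le\frac8{11i}.\]
Therefore $\spread(u)^2\le\frac{64}{121}\cdot\frac{\pi^2}6<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $\epsilon_0$ be small enough for Section \ref{sec:excess}, and put $B=220$. We use induction on $m$. For $m=1$, condition (b) excludes collisions. Let $m\ge2$ and let $t_0$ minimize $D$. If $D(t_0)=0$, then Proposition \ref{prop:shape} and its time reversal leave at most one collision.

Suppose $D(t_0)>0$. By time reversal it suffices to show that there are at most $\frac12mB^{m-1}$ collisions at times $t\ge t_0$, and we may assume $t_0<\max I$. Let $\omega$ and $h$ be as in Proposition \ref{prop:shape}. Given $t_\nu<\max I$, apply Lemma \ref{lem:gap} to $\omega(t_\nu)$ to obtain an integer $j_\nu$ and a partition. Let $t_{\nu+1}$ be the first time at which $\omega$ has traveled a further length $h/(11\sqrt2\,j_\nu^2)$, or $\max I$ if there is no such time. The total length is at most $7h$ and $j_\nu<m$, so the process stops. Allowing for the last step,
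\[\sum_\nu j_\nu^{-2}\le77\sqrt2+1<110.\]

On $[t_\nu,t_{\nu+1}]$ each difference $\omega_i-\omega_{i'}$ changes by at most $h/(11j_\nu^2)$. So curves in different classes do not meet over this interval, nor, by continuity, over a neighborhood of it in $I$. There each class is a cluster, of size $m_l\le m-j_\nu$. By induction, the number of collisions with times in $[t_\nu,t_{\nu+1}]$ is at most
\[\sum_lm_lB^{m_l-1}\le mB^{m-1-j_\nu}\le mB^{m-2}j_\nu^{-2}.\]
The sum over $\nu$ is at most $110\,mB^{m-2}=\frac12mB^{m-1}$.
\end{proof}

\section{Total Strength}\label{sec:strength}

In this section $G$ is a finite network with at most $k$ ends, lying in the region $\{|x|\le\eta\}$ of an $\eta$-chart, and $\eta$ is below a small absolute constant. We begin with three consequences of stationarity.

\begin{lemma}\label{lem:apriori}
\leavevmode
\begin{enumerate}
\item $\mu(G)\le k$.
\item The multiplicities of the edges at any vertex sum to at most $k$.
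\item For almost every $t$, we have $2\sum_{x\in G,\ x^1=t}\Theta(x)|s^1(x)|\le(1+O(\eta))k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{eq:fv} to $f=\frac12|x|^2$, which has $\nabla^2f(s,s)\ge\frac12$. This gives $\mu(G)\le4\eta k$.

For (2), let $v$ be a singular point, and repeat the proof of \eqref{eq:fv} with the convex function $f=d(v,\cdot)$. The sum of the multiplicities at $v$ appears as an extra term on the left, and the right side is at most $k$.

For (3), let $\{x^1=t\}$ be transverse to $G$ and free of vertices, and do the same with $f=|x^1-t|$. The extra term is the left side of (3), and $\int_G|\nabla^2f(s,s)|\,d\mu=O(\eta k)$ by (C1) and (1).
\end{proof}

\begin{definition}
The \emph{strength} $\strength(v)$ of a singular point $v$ is the maximum of $|s\wedge s'|$ over the unit tangents $s,s'$ of edges at $v$.
\end{definition}

\begin{proposition}\label{prop:strength}
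The sum of the strengths of the singular points of $G$ is at most $12n^2k^2$.
\end{proposition}

We need two lemmas. The first is the planar case of Serre's inequality \cite{Serre1}, with a worse constant, and we include a short proof.

\begin{lemma}\label{lem:serre}
Let $T$ be a smooth, compactly supported field of positive semidefinite symmetric $2\times2$ matrices on $\R^2$, with row-wise divergence $(f_1,f_2)$. Then $\int\det T\le3\|f_1\|_{L^1}\|f_2\|_{L^1}$.
\end{lemma}

\begin{proof}
In coordinates $(x,y)$, put $P=\int_{-\infty}^yT_{11}$ and $Q=\int_y^\infty T_{12}$. Since $\frac d{dx}\int T_{11}\,dy=\int f_1\,dy$, we have $0\le P\le\|f_1\|_{L^1}$. Likewise $\int T_{22}\,dx\le\|f_2\|_{L^1}$. From $\partial_xQ=T_{22}+\int_y^\infty f_2$ we then get $|Q|\le2\|f_2\|_{L^1}$. Finally,
\[\frac d{dx}\int T_{12}P\,dy=\int\big((f_2-\partial_yT_{22})P+(f_1-\partial_yT_{12})Q\big)\,dy=\int(f_2P+f_1Q+\det T)\,dy.\]
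Integrating in $x$ gives the result.
\end{proof}

\begin{lemma}\label{lem:polygon}
If finitely many nonzero vectors $b_i\in\R^2$ sum to zero, then
\[\max_{i,j}|b_i\wedge b_j|\le\sum_{i<j}\Big(1-\frac{\angle(b_i,b_j)}\pi\Big)|b_i\wedge b_j|.\]
\end{lemma}

\begin{proof}
Take a line through the origin containing no $b_i$. Let $S$ be the sum of $|b_i\wedge b_j|$ over the pairs lying on the same side of it. For a uniformly random line, the mean of $S$ is the right side above. So it suffices to show that $|b_i\wedge b_j|\le S$ when $b_i$ and $b_j$ lie on opposite sides.

Let $b$ be the sum of the vectors on the side of $b_i$, so that $-b$ is the sum of the others. There are $\alpha,\beta\in(0,1]$ such that $b_i-\alpha b$ and $b_j+\beta b$ lie on the line. Their wedge product vanishes, so
\[|b_i\wedge b_j|=|\alpha\,b\wedge b_j-\beta\,b_i\wedge b|\le|b\wedge b_j|+|b_i\wedge b|\le S.\qedhere\]
\end{proof}

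\begin{proof}[Proof of Proposition \ref{prop:strength}]
Let $f=(x^\alpha,x^\beta)$ be a pair of coordinates, and put $u=df(s)$. It suffices to prove that
\begin{equation}\label{eq:planar}
\sum_v\max_{i,j}|u_i\wedge u_j|\le24k^2,
\end{equation}
where the $u_i$ correspond to the outgoing unit tangents at the singular point $v$. Indeed, we can then sum over the $\binom n2$ pairs $\alpha<\beta$.

Consider the matrix-valued measure $T=f_\#(u\otimes u\,\mu)$ on $\R^2$. Integrating by parts along the edges, we find that its divergence has no contribution from the balanced vertices. The ends contribute mass at most $(1+O(\eta))k$, and the edges contribute $\int|u'|\,d\mu=O(\eta k)$. So the divergence has mass at most $2k$.

Let $\varphi_\tau$ be a nonnegative radial mollifier at scale $\tau$, and let $\Phi_\tau=\varphi_\tau*\varphi_\tau$. Lemma \ref{lem:serre} gives
\[\frac12\iint_{G\times G}|u(x)\wedge u(x')|^2\,\Phi_\tau(f(x)-f(x'))\,d\mu(x)\,d\mu(x')=\int\det(T*\varphi_\tau)\le12k^2.\]
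Cut each edge at its midpoint, and keep only those $(x,x')$ which lie on two distinct half-edges at a common singular point. Rescale arclength from that point by $\tau$ and let $\tau\to0$. By Fatou's lemma, an unordered pair $i,j$ of half-edges contributes at least
\[\Theta_i\Theta_j|u_i\wedge u_j|^2\int_0^\infty\!\!\int_0^\infty\Phi_1(\sigma u_i-\sigma'u_j)\,d\sigma\,d\sigma'=\Theta_i\Theta_j|u_i\wedge u_j|\,\frac{\pi-\angle(u_i,u_j)}{2\pi}.\]
Here we used that $\Phi_1$ is radial with integral one, and pairs with $u_i\wedge u_j=0$ are omitted. Now Lemma \ref{lem:polygon}, applied to the nonzero vectors $b_i=\Theta_iu_i$, gives \eqref{eq:planar}, because $\Theta_i\ge1$.
\end{proof}

\section{The Global Argument}\label{sec:global}

We now prove Theorem \ref{thm:technical}. The idea is to sort the edges by direction, using a randomly shifted grid. Since the total strength is polynomial in $n$ and $k$, only polynomially many vertices have edges of different sorts. Away from those vertices, the edges of each sort form clusters.

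\begin{proof}[Proof of Theorem \ref{thm:technical}]
Let $G$ be the network, and let $c_1$ be a small absolute constant. Put $\delta=c_1/(nk)$ and $\eta=c_1^2n^{-3}k^{-2}$. The $O(\cdot)$ constants below do not depend on $c_1$.

\smallskip
\emph{Step 1: labels.} Choose $\xi$ uniformly at random in $[0,\delta)$. The \emph{label} of a unit tangent $s$ is the integer matrix with entries $\lfloor(s^\alpha s^\beta-\xi)/\delta\rfloor$. The vectors $s$ and $-s$ have the same label. On a set of tangents over which each product $s^\alpha s^\beta$ varies by at most $y$, the label is nonconstant with probability at most $n^2y/\delta$.

Along an edge of length $l$ we may take $y=O(\eta l)$. By Lemma \ref{lem:apriori}(1), the probability that the label is nonconstant on some edge is $O(n^2\eta k/\delta)=O(c_1)$, which we may assume is at most $\frac14$.

Call a singular point $v$ \emph{mixed} if its tangents do not all have the same label. Two tangents $s,s'$ at $v$ have the same $g$-length, so $\min_\pm|s\pm s'|=O(|s\wedge s'|)$. We may therefore take $y=O(\strength(v))$. By Proposition \ref{prop:strength}, the expected number of mixed points is $O(n^4k^2/\delta)$.

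By Markov's inequality, we can fix $\xi$ so that every edge has a constant label and there are $O(n^4k^2/\delta)$ mixed points. Call the mixed points and the ends \emph{exceptional}. Their number is $Q=O(n^5k^3/c_1)$.

\smallskip
\emph{Step 2: edges with one label.} Let $G_\Lambda$ be the union of the closed edges with a given label $\Lambda$, and let $Q_\Lambda$ be the number of exceptional points in it. By Lemma \ref{lem:apriori}(2), $\sum_\Lambda Q_\Lambda\le kQ$.

Two tangents of $G_\Lambda$ satisfy $|s\otimes s-s'\otimes s'|\le n\delta$ in the Hilbert--Schmidt norm, and both have Euclidean length $1+O(\eta)$. Hence $\min_\pm|s\pm s'|=O(n\delta+\eta)$. After rotating the chart, we can therefore orient the edges of $G_\Lambda$ so that
\[|s-E_1|=O(c_1/k).\]
At a non-exceptional vertex of $G_\Lambda$, all edges of $G$ belong to $G_\Lambda$. Let $m_-$ and $m_+$ be the total incoming and outgoing multiplicities there. We have $m_-+m_+\le k$, so the first component of the balancing condition gives $|m_+-m_-|=O(c_1)$. As these are integers, $m_+=m_-$. In particular, $x^1$ attains its extreme values on $G_\Lambda$ at exceptional points.

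\smallskip
\emph{Step 3: slicing.} Consider the at most $Q_\Lambda$ values of $x^1$ at exceptional points of $G_\Lambda$, and an open interval between two consecutive ones. Replace each edge by $\Theta$ copies, and match incoming with outgoing copies at each vertex. This writes the part of $G_\Lambda$ over the interval as a union of some number $m$ of curves. By Lemma \ref{lem:apriori}(3),
\[2m\,(1-O(c_1/k))\le k+O(\eta k).\]
So $2m<k+1$, that is, $m\le k/2$.

If $c_1$ is small, these curves form an $\epsilon_0$-cluster over every compact subinterval, and the singular points of $G$ on them are collisions. By Theorem \ref{thm:cluster}, at most $k\,220^{k/2}$ singular points of $G$ lie in $G_\Lambda$ over the interval. At each dividing value of $x^1$ there are at most $k/2$ non-exceptional vertices of $G_\Lambda$, since each of them starts a curve over the next interval. The total number of singular points is thus at most
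\[Q+\sum_\Lambda Q_\Lambda\big(k\,220^{k/2}+k\big)\le Cn^5k^5\,220^{k/2}.\qedhere\]
\end{proof}

\section{Networks with Many Singular Points}\label{sec:examples}

In this section we prove Theorem \ref{thm:lower}. The examples consist of horizontal layers. Each layer uses a bounded number of strands, and the spacing of the vertices doubles from one layer to the next. We first solve the linearized problem exactly, and then perturb.

Let $\mathcal A$ be one of the lists $(1,2,2)$ and $(3,4,12)$, and let $W$ be the sum of its entries, so $W=5$ or $W=19$. In each list the reciprocals of the odd entries and the reciprocals of the even entries have the same sum $\sigma$:
\[1=\tfrac12+\tfrac12,\qquad\tfrac13=\tfrac14+\tfrac1{12}.\]
Fix $J\ge1$. In the $(t,y)$-plane, define rows of vertices
\[R_{\pm j}=2^j\Z\times\{\pm h_j\},\qquad h_j=\tfrac13(4^j-1),\qquad0\le j\le J.\]
For each $0\le j<J$ and each entry $a$ of $\mathcal A$, join every $(t,h_{j+1})\in R_{j+1}$ to the two points $(t\pm2^ja,h_j)\in R_j$. These edges have slopes $\pm2^j/a$. A repeated entry gives two coincident edges. Add the mirror images of all the edges in the $t$-axis, and call the resulting graph $Y$. Its vertices outside $R_{\pm J}$ are called \emph{free}.

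\begin{lemma}\label{lem:model}
The graph $Y$ has the following properties.
\begin{enumerate}
\item Near each vertex, its edges are symmetric about the vertical line through it.
\item At a free vertex, the slopes of the edges leaving to the right sum to zero.
\item A vertical line containing no vertex meets $2WJ$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le j<J$, the vertex $(2^ji,h_j)$ is joined to $R_{j+1}$ by one edge on each side for every entry $a\equiv i\pmod2$. This gives (1). The upward edges on its right have total slope $2^j\sigma$, whatever the parity of $i$. If $j>0$, the downward edges on its right have total slope $-\sum_a2^{j-1}/a=-2^j\sigma$. If $j=0$, the mirror symmetry gives the same value. This proves (2).

By (1), the number in (3) does not depend on the line, so we may compute its average. In each period $2^{j+1}$, the entry $a$ contributes two edges of horizontal extent $2^ja$ between $R_j$ and $R_{j+1}$. So each of the $2J$ layers contributes $W$.
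\end{proof}

\begin{lemma}\label{lem:perturb}
For small $\epsilon>0$, the free vertices $(t_v,y_v)$ can be moved so that the straight-edged graph $Y_\epsilon$ with vertices $(t_v,\epsilon y_v)$ is balanced at every free vertex. The displacements depend continuously on $\epsilon$ and tend to zero with it. The graph $Y_\epsilon$ is $2^J$-periodic in $t$ and symmetric in both axes.
\end{lemma}

\begin{proof}
Work modulo the period $2^J$. Let $z$ list the positions of the free vertices, and let $z_0$ be their positions in $Y$. For an edge $e$, let $\Delta t_e>0$ and $\Delta y_e$ be its increments. The function
\[S_\epsilon(z)=\sum_e\frac{\Delta y_e^2}{\sqrt{\Delta t_e^2+\epsilon^2\Delta y_e^2}+\Delta t_e}\]
is smooth in $(\epsilon,z)$ near $(0,z_0)$. The length of the graph with vertices $(t_v,\epsilon y_v)$ is $\sum_e\Delta t_e+\epsilon^2S_\epsilon(z)$. By Lemma \ref{lem:model}(1), $\sum_e\Delta t_e$ does not depend on $z$. So for $\epsilon>0$, critical points of $S_\epsilon$ give balanced graphs.

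We have $S_0=\sum_e\Delta y_e^2/(2\Delta t_e)$. Write $u_e=\Delta y_e/\Delta t_e$. The critical point equations for $S_0$ say that, at each free vertex, $\sum u_e$ and $\sum u_e^2$ are the same on the left as on the right. They hold at $z_0$ by Lemma \ref{lem:model}(1) and (2). The second variation is
\[\sum_e\frac{(\Delta\dot y_e-u_e\Delta\dot t_e)^2}{\Delta t_e}.\]
If it vanishes, then the relative displacement of the endpoints of each edge is parallel to that edge. Each free vertex is joined to the next row outward by two edges of different slopes, and $R_{\pm J}$ is fixed. Working inward row by row, we see that all displacements vanish.

So $z_0$ is a nondegenerate critical point, and the implicit function theorem applies. The symmetries follow from the uniqueness in that theorem.
\end{proof}

For small $\epsilon$, the vertices of $R_0$ remain distinct in $Y_\epsilon$. They are singular points, since nonparallel edges meet at each of them.

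\begin{proof}[Proof of Theorem \ref{thm:lower}]
(1) Let $J=\lfloor k/(2W)\rfloor$, which we may assume is positive. Restrict $Y_\epsilon$ to the strip $\frac12\le t\le2^J-\frac12$, and extend the edges leaving the strip to rays. The strip contains no vertex of $R_{\pm J}$, so the result is an ISGN. It has at least $2^J-1$ singular points in $[0,2^J]\times[-1,1]$. It is a union of $2WJ$ graphs of functions of $t$, whose slopes tend to zero and whose values tend to zero locally uniformly as $\epsilon\to0$. Adding $k-2WJ$ distinct horizontal lines which tend to the $t$-axis gives the required sequence.

Suppose $\mathcal A=(3,4,12)$. Two distinct collinear edges of $Y$ lie in different layers, so they are either disjoint or leave a common vertex on opposite sides. Each of these conditions persists under small displacements of the vertices, as does non-collinearity. Thus no two edges in the strip overlap, and hence no two rays do. None of them is horizontal, so every multiplicity is one.

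(2) Take $\mathcal A=(1,2,2)$, and scale $Y_\epsilon$ by $2^{-J}$ so that its period is $1$. Modulo the period, its only unbalanced vertices are two points $P_\pm=(0,\pm b)$. By symmetry, the outgoing unit tangents at $P_\pm$ sum to $(0,\mp F)$. Here $b$ and $F$ are positive, depend continuously on $\epsilon$, and tend to zero with it.

Fix positive integers $i,i'$, and define $\phi\in(0,\frac\pi3)$ and $H$ by
\[2\cos\phi=1+F,\qquad i'H=2b+i\cot\phi.\]
Add the segment $[P_-,P_+]$, and the two segments from $P_+$ to $P_-+(\pm i,i'H)$, which make angle $\phi$ with the vertical. The image in $\R^2/(\Z\times H\Z)$ is balanced at $P_\pm$, so it is an ISGN. It has at least $2^J$ singular points. If $J$ is large in terms of $i$ and then $\epsilon$ is small, its length satisfies $10J\le L\le11J$.

As $\epsilon\to0$, the number $H$ tends continuously from above to $H_0=i/(\sqrt3\,i')$. So it takes every value in some interval $(H_0,H_0+\delta)$. The numbers $H_0$ are dense in $(0,\infty)$. Hence, for each integer $L_0$, there is an open dense set of $H$ whose tori contain an ISGN of length $L\ge L_0$ with at least $2^{L/11}$ singular points. The intersection of these sets over $L_0$ is residual.
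\end{proof}

\section{Proof of Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the ISGN. We may assume that it meets $B_{1/2}(p)$. Then $L\ge2\sin\frac12$ by Lemma \ref{lem:mono}, so $k=\lfloor5L\rfloor\ge4$. Take $\eta$ from Theorem \ref{thm:technical} and $\rho$ from Lemma \ref{lem:chart}, and put $r_0=\rho\eta/4$. Thus $r_0^{-1}\le Cn^{13/2}k^4$.

Let $q\in X\cap B_{1/2}(p)$. By Lemma \ref{lem:mono}, $\mu(B_{2r_0}(q))<5Lr_0$. So there is an $r\in(r_0,2r_0)$ for which $X\cap\overline{B_r(q)}$ is a finite network with at most $k$ ends. In the chart of Lemma \ref{lem:chart}, this network lies in $\{|x|\le\eta\}$. By Theorem \ref{thm:technical}, $X$ has at most $Cn^5k^5\,220^{k/2}$ singular points in $B_{r_0}(q)$.

Take a maximal $r_0$-separated subset of $X\cap B_{1/2}(p)$. The balls of radius $r_0/2$ about its points are disjoint, and each has measure at least $r_0/2$. So the subset has at most $2L/r_0$ points, and the balls of radius $r_0$ about them cover $X\cap B_{1/2}(p)$. The number of singular points in $B_{1/2}(p)$ is therefore at most $Cn^{12}L^{10}\,220^{5L/2}$. Since $\frac52\log220<13.5$, this is at most $Cn^{12}e^{14L}$.
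\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Multiply the metric by a large constant, depending on $M,U,V$, so that for every $p\in\overline U$ the hypotheses of Theorem \ref{thm:main} hold and $B_1(p)\subset V$. Cover $\overline U$ by finitely many of the balls $B_{1/2}(p)$, and apply the theorem in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
(1) By the balancing condition, a finite network lies in the convex hull of its ends. We may therefore assume $k\geq 2$ and regard it as a network in $\R^k$. After scaling, Theorem \ref{thm:technical} applies in the standard coordinates. It gives the bound $Ck^{10}\,220^{k/2}$, which is at most $C\,15^k$ because $220<15^2$.

(2) Place the origin on the line, and choose $R$ with $K\subset B_R(0)$. The length of $X_i$ in $\overline{B_{2R}(0)}\setminus B_R(0)$ tends to $2kR$. By the coarea inequality, for large $i$ there is an $r\in(R,2R)$ for which $X_i\cap\overline{B_r(0)}$ is a finite network with at most $2k$ ends. Now apply (1).

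(3) Since $n\ge2$, a vector of norm $\iota$ is a sum of $\max(2,\lceil\iota\rceil)\le\iota+2$ unit vectors. So we can balance all the vertices by attaching at most $I+2b$ rays. Intersecting with a large ball gives a finite network with at most $I+2b$ ends. Each original vertex of degree at least three is a singular point of it, and (1) applies.
\end{proof}

\begin{thebibliography}{FKM}

\bibitem[AA]{AA} W.~K. Allard and F.~J. Almgren, Jr., \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976), 83--97.

\bibitem[Bo]{Bosch} H.~Bosch, \emph{A partial $\epsilon$-regularity theorem for integral stationary geodesic networks in $\R^n$}, arXiv:2607.23872 (2026).

\bibitem[BFK]{BFK} D.~Burago, S.~Ferleger and A.~Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. (2) \textbf{147} (1998), 695--708.

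\bibitem[BI]{BI} D.~Burago and S.~Ivanov, \emph{Examples of exponentially many collisions in a hard ball system}, arXiv:1809.02800.

\bibitem[Bu]{Burdzy} K.~Burdzy, \emph{An improved upper bound on the number of billiard ball collisions}, arXiv:2107.10362.

\bibitem[FKM]{FKM} J.~F\'ejoz, A.~Knauf and R.~Montgomery, \emph{Lagrangian relations and linear point billiards}, Nonlinearity \textbf{30} (2017); arXiv:1606.01420.

\bibitem[Fr]{Frolov} Frolov, preprint on geodesic nets in the Euclidean plane and on surfaces (2026), as cited in \cite{Bosch}.

\bibitem[Il]{Ill} R.~Illner, \emph{On the number of collisions in a hard sphere particle system in all space}, Transport Theory Statist. Phys. \textbf{18} (1989), 71--86.

\bibitem[NP]{NP} A.~Nabutovsky and F.~Parsch, \emph{Geodesic nets: some examples and open problems}, arXiv:1904.00483.

\bibitem[Se1]{Serre1} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

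\bibitem[Se2]{Serre2} D.~Serre, \emph{Estimating the number and the strength of collisions in molecular dynamics}, arXiv:1903.05866.

\bibitem[Va]{Vas} L.~N. Vaserstein, \emph{On systems of particles with finite-range and/or repulsive interactions}, Comm. Math. Phys. \textbf{69} (1979), 31--56.

\end{thebibliography}

\end{document}
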